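\documentclass{amsart}

\usepackage{amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cmp}{cmp}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\E}{E}

\begin{document}
\title[Relational Constraints and Robust Satisfiability]
{On Classes of Functions Closed under Variable Substitutions and the Robust Satisfiability of Relational Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brakensiek, Guruswami and Sandeep conjectured that a promise constraint satisfaction problem has a robust algorithm exactly when it is solved by the basic semidefinite relaxation. Assuming $\mathrm{P}\neq\mathrm{NP}$, the conjecture is disproved by constraints on a four-element set that are solved even by linear programming, and it is shown that no system of identities between variable substitutions characterizes robust satisfiability. Under the Unique Games Conjecture, there is also a counterexample consisting of one constraint on a two-element set.
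\end{abstract}

\maketitle

\section{Basic Concepts and Terminology}

In \cite{Pi} Pippenger proved that a class of functions of several variables, from one finite set to another, is closed under substitution of variables for variables precisely when it can be defined by pairs of relations, which he called constraints. Couceiro and Foldes \cite{CF} carried this Galois theory over to arbitrary sets. Under the name of minions, the same classes now govern promise constraint satisfaction. The identities satisfied in the class defined by a finite set of constraints determine the complexity of the associated problem \cite{BBKO}. They also decide whether it is solved by linear programming \cite{BBKO}, by semidefinite programming \cite{BGS,CZ}, or by a given level of the usual hierarchies \cite{BHZ}.

These results concern systems of conditions that can all be met. An algorithm is called robust if it meets almost all the conditions whenever almost all of them can be met, a notion due to Zwick \cite{Z}. For ordinary constraint satisfaction, where the two relations of each constraint coincide, Barto and Kozik \cite{BK} proved the conjecture of Guruswami and Zhou \cite{GZ}: if $\mathrm{P}\neq\mathrm{NP}$, a robust algorithm exists exactly for the problems of bounded width. (The negative half rests on \cite{H} and \cite{DK}.) These are also the problems solved by the basic semidefinite relaxation. For pairs of relations the question was taken up by Brakensiek, Guruswami and Sandeep in \cite{BGS}. They gave robust algorithms for the classes containing the majority functions or the alternating threshold functions, and conjectured that in general a robust algorithm exists if and only if the semidefinite relaxation solves the problem. Further algorithms and lower bounds were obtained in \cite{BC}. Under the Unique Games Conjecture, the ``only if'' part follows from Raghavendra's theorem \cite{Rag}.

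In this paper we show that the ``if'' part is false. Theorem 1 gives a problem on four elements which is solved by linear programming, and whose robust version is NP-hard. Theorem 2 deduces that the conjecture cannot be repaired by changing the relaxation, as long as the relaxation is described by identities. Theorem 3 gives a counterexample on two elements, where the hardness depends on the Unique Games Conjecture.

Both examples round an exact solution of the relaxation by means of a $p$-adic valuation, which is destroyed by arbitrarily small real errors. Colourings of this kind go back to Rado \cite{Rado} and Monsky \cite{Mon}. Larrauri \cite{L} has shown, by means of tilings, that the rounding of exact linear programming solutions can be complicated in other respects. Variables that record the comparison of two quantities occur in the examples of Mottet \cite{Mot}.

Let $A$ and $B$ be non-empty sets. An $m$-ary \emph{constraint} is a pair $(R,S)$ with \emph{antecedent} $R\subseteq A^m$ and \emph{consequent} $S\subseteq B^m$. A function $f:A^n\rightarrow B$ \emph{satisfies} $(R,S)$ if, applied to the rows of any $m\times n$ matrix with columns in $R$, it yields a member of $S$. A \emph{template} is a finite set $\Gamma$ of constraints, with $A$ and $B$ finite, all of which are satisfied by one and the same unary function. We write $\Pol\Gamma$ for the class of functions that satisfy every member of $\Gamma$.

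A \emph{clause} consists of an $m$-ary member $(R,S)$ of $\Gamma$ and an $m$-tuple of variables, its \emph{scope}. An \emph{instance} is a non-empty finite list of clauses, with repetitions allowed. An $A$-valued assignment to the variables \emph{meets} the clause if it sends the scope into $R$, and a $B$-valued assignment meets it if it sends the scope into $S$. The largest fractions of clauses that can be met in these two senses are denoted by $\val_A$ and $\val_B$. A \emph{robust algorithm} for $\Gamma$ is a polynomial time algorithm which, on every instance with $\val_A\geq 1-\varepsilon$, finds a $B$-valued assignment meeting a fraction $1-\varphi(\varepsilon)$ or more of the clauses, where $\varphi(\varepsilon)\rightarrow 0$ as $\varepsilon\rightarrow 0$. To cover randomized algorithms, the hypothesis $\mathrm{P}\neq\mathrm{NP}$ should be replaced throughout by $\mathrm{NP}\not\subseteq\mathrm{BPP}$.

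A \emph{linear solution} of an instance gives to each variable $x$ a probability distribution $p_x$ on $A$, and to each clause a probability distribution on its antecedent, whose marginals are the distributions $p_x$ of the variables in the scope. A \emph{semidefinite solution} consists of a unit vector $v_0$ and vectors $v_{x,a}$, $a\in A$, in a Euclidean space, together with a probability distribution, for each clause, on the $A$-valued assignments to its variables. It is required that, whenever $x$ and $x'$ occur in the clause,
\begin{displaymath}
\langle v_0,v_{x,a}\rangle=\Pr[x=a]\qquad\textrm{and}\qquad
\langle v_{x,a},v_{x',a'}\rangle=\Pr[x=a,\ x'=a'].
\end{displaymath}
Its \emph{value} is the average, over the clauses, of the probability that the clause is met. We say that $\Gamma$ is \emph{solved by linear programming} if $\val_B=1$ for every instance with a linear solution. It is \emph{solved by semidefinite programming} if $\val_B=1$ for every instance with a semidefinite solution of value $1$. The first property implies the second, since a semidefinite solution of value $1$ contains a linear solution.

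\section{Constraints Defined by the $2$-adic Absolute Value}

In Sections 2 to 4 we take $A=B=\{0,1\}^2=\{00,01,10,11\}$. For a rational number $a$, let $|a|_2$ be its $2$-adic absolute value. Thus $|0|_2=0$, and $|a|_2=2^{-k}$ if $a$ is $2^k$ times a quotient of odd integers. For $a,b\in\mathbb{Q}$ put
\begin{displaymath}
\cmp(a,b)=\left\{
\begin{array}{ll}
10 & \textrm{if } |a|_2>|b|_2,\\
01 & \textrm{if } |a|_2<|b|_2,\\
11 & \textrm{if } |a|_2=|b|_2\neq 0,\\
00 & \textrm{if } a=b=0.
\end{array}\right.
\end{displaymath}
Note that $\cmp$ is the identity on $\{0,1\}^2$. For ${\bf a}\in\mathbb{Q}^4$ let $\cmp({\bf a})$ be the $16$-tuple $(\cmp(a_i,a_j)\mid 1\leq i,j\leq 4)$. For $P\subseteq\{0,1\}^4$ let $\aff P$ be the set of rational affine combinations of members of $P$, and define
\begin{displaymath}
R_P=\{\cmp({\bf a}):{\bf a}\in P\},\qquad S_P=\{\cmp({\bf a}):{\bf a}\in\aff P\}.
\end{displaymath}
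Let $\Gamma_0$ consist of all the constraints $(R_P,S_P)$, including the empty one, together with the binary equality constraint. The identity map satisfies each of them, so $\Gamma_0$ is a template.

For ${\bf w}\in\mathbb{Q}^n$ with $w_1+\cdots+w_n=1$, define $f_{\bf w}:A^n\rightarrow B$ by
\begin{displaymath}
f_{\bf w}((a_1,b_1),\ldots,(a_n,b_n))=\cmp\Big(\sum_t w_ta_t,\ \sum_t w_tb_t\Big).
\end{displaymath}
We also fix a $\mathbb{Q}$-linear map $\lambda:\mathbb{R}\rightarrow\mathbb{Q}$ with $\lambda(1)=1$.

\begin{proposition}
Every $f_{\bf w}$ belongs to $\Pol\Gamma_0$, and $\Gamma_0$ is solved by linear programming.
\end{proposition}

\begin{proof}
If a matrix has columns $\cmp({\bf a}^1),\ldots,\cmp({\bf a}^n)$ with all ${\bf a}^t\in P$, then $f_{\bf w}$ sends it to $\cmp(\sum_t w_t{\bf a}^t)$, which is in $S_P$. Every function satisfies the equality constraint.

Given a linear solution, let $(a_x,b_x)\in\mathbb{R}^2$ be the mean of $p_x$, and assign $\cmp(\lambda(a_x),\lambda(b_x))$ to $x$. Equality clauses are met. The distribution attached to any other clause may be viewed as a distribution $q$ on the corresponding set $P$. The numbers $\lambda(q({\bf a}))$ are rational and have sum $1$, so ${\bf c}=\sum_{{\bf a}\in P}\lambda(q({\bf a})){\bf a}$ lies in $\aff P$. The variable in position $(i,j)$ of the scope receives $\cmp(c_i,c_j)$. Hence the scope is sent to $\cmp({\bf c})\in S_P$.
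\end{proof}

In particular $\Pol\Gamma_0$ contains a symmetric function of every arity.

\section{Tables of Comparisons and Parity Functions}

Let $\Omega$ be a non-empty finite set. A \emph{table} on $\Omega$ is a map $\sigma$ which assigns an element of $\{0,1\}^2$ to each ordered pair of subsets of $\Omega$. We think of these pairs as variables. A \emph{test} is a quintuple $(X_1,X_2,X_3,X_4;D)$ of subsets of $\Omega$, where $D$ is omitted if $D=\Omega$. It stands for the clause with scope $((X_i,X_j)\mid 1\leq i,j\leq 4)$ and constraint $(R_P,S_P)$, where
\begin{displaymath}
P=\{(1_{X_1}(\omega),\ldots,1_{X_4}(\omega)):\omega\in D\}.
\end{displaymath}
We say that $\sigma$ \emph{passes} the test if it sends the scope into $S_P$. This means that there is a rational signed measure $\mu$ on $\Omega$, supported on $D$ and with $\mu(\Omega)=1$, such that
\begin{displaymath}
\sigma(X_i,X_j)=\cmp(\mu(X_i),\mu(X_j))\qquad\textrm{for all } i,j.
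\end{displaymath}
The measure may vary from one test to another.

Fix $\varepsilon$ with $0<\varepsilon<1/2$, and two sets $C,C'\subseteq\Omega$. They divide $\Omega$ into four parts, some of which may be empty. For $d\in[0,1]^4$, a \emph{$d$-set} is a random subset of $\Omega$ that contains the points independently, those of the $i$th part with probability $d_i$. We call $d$ its \emph{density}. A \emph{uniform} set has all densities $1/2$, and a \emph{sparse} set has all densities $\varepsilon$. A \emph{generic} set is a $d$-set whose density is first drawn uniformly from $[1/8,7/8]^4$. We consider six \emph{kinds} of random set $Y$: generic, uniform, sparse, and the three fixed sets $C$, $C'$ and $\Omega$. Each of them is a $d$-set for a fixed or random $d$.

Choose the following independently: generic sets $G,G',G''$; uniform sets $W,W'$; an $a$-set $V$, where $a$ is drawn uniformly from $[1/4,1/2]^4$; and a set $Y$ of each kind. For each $Y$ put
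\begin{displaymath}
Z_1=Y\cap W,\qquad Z_2=Y\setminus W,\qquad Z_3=W\setminus Y.
\end{displaymath}
For disjoint $X,X'$ let $[X,X']$ denote the test $(X,X',X\cup X',G)$. We use forty random tests:
\begin{itemize}
\item[(T1)] for each of the six kinds, the tests $[Z_1,Z_2]$, $[Z_1,Z_3]$, $[Z_2,Z_3]$ and $[Z_j,V\setminus Z_j]$, $j=1,2,3$;
\item[(T2)] $(G,G',G'',\Omega)$;
\item[(T3)] $(W,W',G,G)$;
\item[(T4)] $(C,C',G,G)$;
\item[(T5)] $(Y,G,G,G;\Omega\setminus Y)$, where $Y$ is sparse.
\end{itemize}
The \emph{defect} of $\sigma$ is the sum of the forty probabilities of failure.

For $I,X\subseteq\Omega$ let $\chi_I(X)\in\{0,1\}$ be the parity of $|I\cap X|$. We say that $\sigma$ \emph{contradicts} $I$ at $(X,X')$ if
\begin{displaymath}
\chi_I(X)\neq\chi_I(X')\qquad\textrm{and}\qquad\sigma(X,X')\neq(\chi_I(X),\chi_I(X')).
\end{displaymath}
We say that $\sigma$ \emph{points to} $I$ if $I$ is non-empty and $\sigma$ contradicts $I$ at a fraction less than $1/32$ of all pairs. This notion does not involve $C$, $C'$ or $\varepsilon$.

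\begin{lemma}
A table points to at most one set.
\end{lemma}

\begin{proof}
Let $I$ and $J$ be distinct and non-empty. For a fraction $1/16$ of all pairs $(X,X')$ we have $\chi_I(X)=\chi_J(X')=1$ and $\chi_I(X')=\chi_J(X)=0$. At each such pair the table contradicts $I$ or $J$.
\end{proof}

Two standard results will be needed.

\emph{Fact 1} (the linearity test of \cite{BLR}; see \cite[Theorem 1.30]{OD}). Let $g$ map the subsets of $\Omega$ to $\{0,1\}$. If $g(W)+g(W')\equiv g(W\triangle W')\pmod 2$ with probability at least $1-\gamma$, then $\Pr[g(W)\neq\chi_I(W)]\leq\gamma$ for some $I\subseteq\Omega$.

\emph{Fact 2} (hypercontractivity; see \cite[Chapter 10]{OD}). On a product of finite probability spaces whose atoms all have probability at least $\alpha$, the noise operator $T_\rho$ satisfies $\|T_\rho f\|_2\leq\|f\|_{q/(q-1)}$ whenever $q>2$ and $0\leq\rho\leq(q-1)^{-1/2}\alpha^{1/2-1/q}$.

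\begin{lemma}
Let $(\xi_\omega,\zeta_\omega)$, $\omega\in\Omega$, be independent pairs of $\{0,1\}$-valued random variables. Suppose that all means lie in $[1/8,7/8]$, and that the correlation coefficient $\rho_\omega$ of each pair satisfies $|\rho_\omega|\leq 1/2$. Then for all $\mathcal{A},\mathcal{B}\subseteq\{0,1\}^\Omega$,
\begin{displaymath}
\Pr[\xi\in\mathcal{A},\ \zeta\in\mathcal{B}]\leq\Pr[\xi\in\mathcal{A}]^{2/3}\Pr[\zeta\in\mathcal{B}]^{1/2}.
\end{displaymath}
\end{lemma}

\begin{proof}
Expand the indicator $f$ of $\mathcal{A}$ and the indicator $h$ of $\mathcal{B}$ in the orthonormal bases of products of the standardized variables $\xi_\omega$ and $\zeta_\omega$, respectively. The left side equals $\sum_J\hat f(J)\hat h(J)\prod_{\omega\in J}\rho_\omega$. By the Cauchy--Schwarz inequality this is at most $\|T_{1/2}f\|_2\|h\|_2$. Now apply Fact 2 with $q=3$ and $\alpha=1/8$, for which $\rho=1/2$ is allowed.
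\end{proof}

\begin{proposition}
There is an absolute constant $\theta_0$, $0<\theta_0<1$, with the following property, for all $\Omega$, $C$, $C'$ and $\varepsilon$. If a table $\sigma$ has defect at most $\theta_0$, then there is a set $I\subseteq\Omega$ such that
\begin{itemize}
\item[(i)] $\sigma$ points to $I$, and $|I|\leq 1/\varepsilon$;
\item[(ii)] $\sigma$ does not contradict $I$ at $(C,C')$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $K=6^4$ and $c=(8K)^{-6}$, and choose $m\geq 3$ with $(1-c)^{m-1}\leq 1/(4m)$. Let
\begin{displaymath}
\tau=\frac{1}{4m},\qquad\gamma=\frac{\tau^2}{100},\qquad t=\frac{\gamma}{12K+1},\qquad\theta_0=t^2.
\end{displaymath}
For a fixed set $G$, we say that $X$ is \emph{above} $G$ if $\sigma(X,G)=10$. We put $g_G(X)=1$ if $\sigma(X,G)=11$, and $g_G(X)=0$ otherwise. Values of $g_G$ are added modulo $2$. Let $\eta(G)$ be the probability that a generic set is above $G$. Let $\theta(G)$ be the sum of the forty probabilities of failure conditioned on $G$, so that $\E\theta(G)\leq\theta_0$. Our aim is to find $G$ such that almost nothing is above $G$, while $g_G$ is close to a non-trivial parity function.

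We begin with two observations. Suppose that $\sigma$ passes $[X,X']$, with measure $\mu$. If $\mu(G)\neq 0$, a set in this test is above $G$ when its measure divided by $\mu(G)$ is not a $2$-adic integer, and $g_G$ is the residue of this quotient modulo $2$ otherwise. If $\mu(G)=0$, a set in the test is above $G$ when its measure is non-zero, and $g_G$ vanishes on it. In both cases we obtain the following rule.
\begin{itemize}
\item[(A)] If $\sigma$ passes $[X,X']$, then the number of sets above $G$ among $X$, $X'$ and $X\cup X'$ is not $1$. If this number is $0$, then $g_G(X\cup X')=g_G(X)+g_G(X')$.
\end{itemize}

Next, condition on the density $d$ of a set $Y$ of any kind. Then $Z_j$ has density $z=d/2$ or $z=(1-d)/2$, with entries at most $1/2$. The densities of $Z_j\cup V$ and $V\setminus Z_j$ have entries $z_i+(1-z_i)a_i$ and $(1-z_i)a_i$. In either case these entries are independent, and each is uniform on a subinterval of $[1/8,3/4]$ of length at least $1/8$. This gives the second observation.
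\begin{itemize}
\item[(B)] Given $d$, the law of the density of $Z_j\cup V$, or of $V\setminus Z_j$, is at most $K$ times the uniform law on $[1/8,7/8]^4$. In particular each of these sets is above $G$ with probability at most $K\eta(G)$.
\end{itemize}

\emph{Claim 1.} If $\eta(G)\leq c$, then $\eta(G)\leq 2\theta(G)$.

{\sl Proof of Claim 1.} Let $Y$ be generic. Suppose that $Y$ is above $G$, and that $\sigma$ passes the tests (T1) for $Y$. By (A), one of $Z_1,Z_2$ is above $G$. By (A) again, so is one of the four sets $Z_j\cup V$, $V\setminus Z_j$ with $j=1,2$.

Let $X$ be any of these four sets. Condition on $d$ and $a$, and let $x$ be the density of $X$. The pairs $(1_Y(\omega),1_X(\omega))$ are then independent. Their correlation coefficient is the difference $\Pr[\omega\in X\mid\omega\in Y]-\Pr[\omega\in X\mid\omega\notin Y]$, multiplied by the ratio of the standard deviations of $1_Y(\omega)$ and $1_X(\omega)$. For $X=Z_j\cup V$ the difference is $(1-a_i)/2\leq 3/8$ and $x_i\in[1/4,3/4]$, so the coefficient is at most $\sqrt{3}/4$. For $X=V\setminus Z_j$ the difference is $-a_i/2$ and $x_i\in[1/8,1/2]$, so the coefficient is at most $1/\sqrt{7}$ in absolute value.

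Write $\eta_d$ for the probability that a $d$-set is above $G$. By Lemma 2, the conditional probability that both $Y$ and $X$ are above $G$ is at most $\eta_d^{2/3}\eta_x^{1/2}$. By (B) and Jensen's inequality, the mean of this bound is at most $K\eta(G)^{7/6}$. Therefore
\begin{displaymath}
\eta(G)\leq\theta(G)+4K\eta(G)^{7/6}.
\end{displaymath}
If $\eta(G)\leq c$, the last term is at most $\eta(G)/2$. This proves Claim 1.

\emph{Claim 2.} A generic set $G$ satisfies $\eta(G)\leq c$ with probability at least $\tau$.

{\sl Proof of Claim 2.} Take independent generic sets $G_1,\ldots,G_m$. With probability at least $1-m^3\theta_0\geq 1/2$, the table passes $(G_i,G_j,G_k,\Omega)$ for all distinct $i,j,k$. In that event the relation ``$G_i$ is above $G_j$'' on distinct indices is asymmetric and transitive, so some $G_i$ has none of the others above it. By symmetry, $G_1$ has none of the others above it with probability at least $1/(2m)$. Thus
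\begin{displaymath}
\frac{1}{2m}\leq\E(1-\eta(G))^{m-1}\leq\Pr[\eta(G)\leq c]+\frac{1}{4m},
\end{displaymath}
which proves Claim 2.

Call $G$ \emph{good} if $\eta(G)\leq c$ and $\theta(G)\leq t$. By Claim 2 and Markov's inequality, a generic set is good with probability at least $\tau-t\geq\tau/2$. By Claim 1, every good $G$ has $\eta(G)\leq 2t$.

\emph{Claim 3.} Let $G$ be good and let $Y$ be of any kind. With probability at least $1-\gamma$, the set $Y$ is not above $G$ and $g_G(Y)=g_G(W)+g_G(Y\triangle W)$.

{\sl Proof of Claim 3.} By (B), with probability at least $1-t-12Kt=1-\gamma$ the table passes the six tests (T1) for $Y$, and none of the six sets $Z_j\cup V$, $V\setminus Z_j$ is above $G$. By (A), no $Z_j$ is then above $G$, and neither is the union of any two of them. The three unions are $Y$, $W$ and $Y\triangle W$. Adding the three equations supplied by (A), we obtain Claim 3.

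\emph{Claim 4.} There is a good $G$ such that $g_G(G')=1$ with probability at least $\tau^2/8$ over a generic set $G'$.

{\sl Proof of Claim 4.} Consider the test (T2). With probability at least $\tau^2/4-4t-\theta_0\geq\tau^2/8$, both $G$ and $G'$ are good, neither is above the other, and the test is passed with some measure $\mu$. Then $|\mu(G')|_2=|\mu(G)|_2$. By Claim 3 for the kind $\Omega$, the set $\Omega$ is not above $G$. As $\mu(\Omega)=1$, we get $\mu(G)\neq 0$, and so $\sigma(G',G)=11$. Claim 4 follows by averaging over $G$.

Fix $G$ as in Claim 4 and write $g=g_G$. By Claim 3 for uniform $Y$, and Fact 1, there is a set $I$ with $\Pr[g(W)\neq\chi_I(W)]\leq\gamma$. For $Y$ of any kind, both $W$ and $Y\triangle W$ are uniform. Hence Claim 3 gives
\begin{equation}\label{eq:parity}
\Pr[\,Y\textrm{ is not above }G\textrm{ and }g(Y)=\chi_I(Y)\,]\geq 1-3\gamma.
\end{equation}

For generic $Y$, it follows that $\chi_I(Y)=1$ with probability at least $\tau^2/8-3\gamma>0$. So $I$ is non-empty.

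For sparse $Y$, passing (T5) implies $\mu(Y)=0$ and hence $g(Y)=0$. So
\begin{displaymath}
\frac{1-(1-2\varepsilon)^{|I|}}{2}=\Pr[\chi_I(Y)=1]\leq 3\gamma+t<\frac{1-e^{-2}}{2},
\end{displaymath}
and therefore $|I|\leq 1/\varepsilon$.

Finally, suppose that $\sigma$ passes $(X,X',G,G)$, that neither $X$ nor $X'$ is above $G$, and that $g(X)\neq g(X')$. Then one of $|\mu(X)|_2$, $|\mu(X')|_2$ equals $|\mu(G)|_2\neq 0$ and the other is smaller, so that $\sigma(X,X')=(g(X),g(X'))$. By \eqref{eq:parity} and (T3), the table contradicts $I$ at $(W,W')$ with probability at most $6\gamma+t<1/32$. This completes the proof of (i). Once $G$ is fixed, neither the test (T4) nor the event in \eqref{eq:parity} for $Y=C$ or $Y=C'$ is random. Having positive probability, all three succeed, and (ii) follows.
\end{proof}

The random densities are essential here. They provide one family of sets that can be halved and subtracted, in the sense of (B), at the cost of a constant factor. With finitely many rational densities and a large $\Omega$, a table could pass the tests (T1) by comparing the densities $2$-adically.

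\section{Templates Solved by Linear Programming without Robust Algorithms}

We combine Proposition 2 with label cover, following the general plan of H\aa stad \cite{H}. Since $|I|$ may be even, its elements could cancel under a projection. As in the work of Holmerin and Khot \cite{HK} on homogeneous equations, this is prevented by smoothness.

\emph{Fact 3} (Khot \cite{K1}). For every $\beta>0$ there are finite sets $\Omega$ and $\Omega'$ for which the following problem is NP-hard. The input is a finite bipartite multigraph with parts $U$ and $U'$, and a map $\pi_e:\Omega\rightarrow\Omega'$ for each edge $e$. For every $u\in U$, any two distinct points of $\Omega$ are identified by $\pi_e$ for at most a fraction $\beta$ of the edges $e$ at $u$. A labelling $\ell$, from $U$ to $\Omega$ and from $U'$ to $\Omega'$, satisfies the edge $e=(u,u')$ if $\pi_e(\ell(u))=\ell(u')$. One has to distinguish the case that some labelling satisfies all the edges from the case that every labelling satisfies at most a fraction $\beta$ of them.

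\begin{theorem}
The template $\Gamma_0$ on the four-element set has the following properties:
\begin{itemize}
\item[(i)] it is solved by linear programming, and hence by semidefinite programming;
\item[(ii)] there is $\delta>0$ such that, for every $\varepsilon>0$, it is NP-hard to distinguish the instances with $\val_A\geq 1-\varepsilon$ from those with $\val_B\leq 1-\delta$.
\end{itemize}
In particular, $\Gamma_0$ has no robust algorithm unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}

\begin{proof}
Part (i) is contained in Proposition 1. For (ii), put $\delta=\theta_0/3000$. We may assume that $\varepsilon$ is rational and less than $1/2$. Take an input of the problem in Fact 3, with $\beta=\varepsilon^2/4$.

The variables of our instance are the triples $(u,X,X')$ with $u\in U$ and $X,X'\subseteq\Omega$, and the triples $(u',H,H')$ with $u'\in U'$ and $H,H'\subseteq\Omega'$. An assignment is thus a family of tables $\sigma_u$ and $\sigma_{u'}$. A random clause is drawn as follows. Choose an edge $e=(u,u')$ and sets $H,H'\subseteq\Omega'$ uniformly and independently, and let $C=\pi_e^{-1}[H]$ and $C'=\pi_e^{-1}[H']$. Then choose uniformly among $41$ options: the equality clause between $(u,C,C')$ and $(u',H,H')$, or one of the forty random tests on the table of $u$.

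Given $e$, the probability of each clause is obtained by integrating polynomials with rational coefficients over boxes with rational corners, and it depends only on $\pi_e$. These probabilities therefore have a common denominator that does not depend on the input. Listing each clause with the corresponding multiplicity, we obtain an instance in polynomial time.

Suppose first that a labelling $\ell$ satisfies all the edges. For every vertex $u$, on either side, assign $(1_X(\ell(u)),1_{X'}(\ell(u)))$ to $(u,X,X')$. This meets all equality clauses, and it sends the scope of a test $(X_1,\ldots,X_4;D)$ into the antecedent whenever $\ell(u)\in D$. Only (T5) can fail, and it does so with probability at most $\varepsilon$. Hence $\val_A\geq 1-\varepsilon$.

Suppose next that some $B$-valued assignment fails less than a fraction $\delta$ of the clauses. Call $(e,H,H')$ \emph{regular} if its equality clause is met and the defect of $\sigma_u$, with respect to $C$ and $C'$, is at most $\theta_0$. By Markov's inequality, the fraction of triples that are not regular is at most $41\delta/\theta_0<1/64$. Call an edge $e$ \emph{regular} if $(e,H,H')$ is regular for more than a fraction $31/32$ of the pairs $(H,H')$. At least half of the edges are regular.

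Whenever the table of a vertex $u$ points to a set, denote this set by $I_u$; it is unique by Lemma 1. Let $e=(u,u')$ be regular. By Proposition 2, the set $I_u$ exists, $|I_u|\leq 1/\varepsilon$, and $\sigma_u$ does not contradict $I_u$ at $(C,C')$ for any regular triple $(e,H,H')$. If $\pi_e$ is injective on $I_u$, then
\begin{displaymath}
\chi_{I_u}(\pi_e^{-1}[H])=\chi_{\pi_e[I_u]}(H)\qquad\textrm{for all } H\subseteq\Omega'.
\end{displaymath}
By the equality clauses, $\sigma_{u'}$ then points to $\pi_e[I_u]$, that is, $I_{u'}=\pi_e[I_u]$.

If $|I_u|\leq 1/\varepsilon$, the map $\pi_e$ fails to be injective on $I_u$ for at most a fraction $\beta/\varepsilon^2=1/4$ of the edges at $u$. So for at least a quarter of all edges, $\pi_e$ maps $I_u$ bijectively onto $I_{u'}$ and $|I_u|\leq 1/\varepsilon$. Label each vertex by a random element of its set, independently, and label the vertices without a set arbitrarily. Each of these edges is satisfied with probability at least $\varepsilon$. Hence some labelling satisfies a fraction at least $\varepsilon/4>\beta$ of the edges. In the second case of Fact 3 we therefore have $\val_B\leq 1-\delta$, and (ii) is proved.

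A robust algorithm would distinguish the two cases of (ii) as soon as $\varphi(\varepsilon)<\delta$.
\end{proof}

The constant $1-\delta$ can be made as small as we wish by changing the template. Consider the template whose constraints are the cartesian products of $k$ members of $\Gamma_0$. It is again solved by linear programming. Replacing an instance by the list of all $k$-tuples of its clauses raises both $\val_A$ and $\val_B$ to the power $k$. Thus, for every $s>0$, there is a template on four elements, solved by linear programming, for which it is NP-hard to distinguish $\val_A\geq 1-\varepsilon$ from $\val_B\leq s$, for every $\varepsilon>0$.

\section{Comparison of Robust Satisfiability and Satisfaction of Identities}

A \emph{system of identities} $\Sigma$ consists of a set of function symbols, each with a positive finite arity, and a set of formal equations
\begin{equation}\label{eq:identity}
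f(x_{l(1)},\ldots,x_{l(n)})\approx g(x_{k(1)},\ldots,x_{k(n')}),
\end{equation}
where $l$ and $k$ are maps into some $\{1,\ldots,r\}$. Both sets may be infinite. A class of functions \emph{satisfies} $\Sigma$ if the symbols can be interpreted by members of the class, of the right arities, so that all the equations hold identically.

The existence of a homomorphism from a fixed minion into $\Pol\Gamma$ is a condition of this form: take a symbol for each element of the minion, and an equation for each variable substitution. So is solvability by linear programming, by semidefinite programming, or by a fixed level of any of the hierarchies treated in \cite{BHZ}. In view of Theorem 1, one might hope that another such condition describes robust satisfiability. This is not so.

\begin{theorem}
There is a sequence of templates $\Delta_1,\Delta_2,\ldots$ such that
\begin{itemize}
\item[(i)] each $\Delta_m$ has a robust algorithm;
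\item[(ii)] every system of identities satisfied by all the classes $\Pol\Delta_m$ is satisfied by $\Pol\Gamma_0$.
\end{itemize}
Consequently, if $\mathrm{P}\neq\mathrm{NP}$, there is no system of identities $\Sigma$ such that the templates with a robust algorithm are exactly those $\Gamma$ for which $\Pol\Gamma$ satisfies $\Sigma$.
\end{theorem}

\begin{proof}
The template $\Delta_m$ has $A=\{0,1\}$ and $B=\{0,1/m,2/m,\ldots,1\}$. It consists of the unary constraint $(\{1\},\{1\})$ and the ternary constraint with antecedent and consequent
\begin{displaymath}
\{(a,b,c)\in A^3:a+b=c\}\qquad\textrm{and}\qquad\{(a,b,c)\in B^3:|a+b-c|\leq 2/m\}.
\end{displaymath}

To prove (i), use linear programming to choose numbers $t_x\in[0,1]$ that minimize the average cost of the clauses. The cost of a unary clause on $x$ is $1-t_x$, and that of a ternary clause on $(x,y,z)$ is $|t_x+t_y-t_z|$. If $\val_A\geq 1-\varepsilon$, the minimum is at most $2\varepsilon$. Round each $t_x$ to a nearest multiple of $1/m$. Every clause of cost less than $1/(2m)$ is then met, so at most a fraction $4m\varepsilon$ of the clauses fail.

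To prove (ii), let each symbol $f$ of $\Sigma$ be interpreted by $f_m\in\Pol\Delta_m$, for every $m$. We view an $n$-ary $f_m$ as a function on the subsets of $\{1,\ldots,n\}$. It takes the value $1$ on the whole set, and
\begin{displaymath}
|f_m(X)+f_m(Y)-f_m(X\cup Y)|\leq 2/m\qquad\textrm{for disjoint } X,Y.
\end{displaymath}
Fix a non-principal ultrafilter on the positive integers, and let $f_\infty$ be the pointwise limit of the $f_m$ along it. This is a function on $A$ with values in the infinite set $[0,1]$, and it is a probability measure on $\{1,\ldots,n\}$. An equation \eqref{eq:identity} of $\Sigma$ holds for every $m$, and so it gives
\begin{displaymath}
f_\infty(l^{-1}[\{s\}])=g_\infty(k^{-1}[\{s\}])\qquad\textrm{for } 1\leq s\leq r.
\end{displaymath}
Put $w^f_i=\lambda(f_\infty(\{i\}))$, with $\lambda$ as in Section 2. Then ${\bf w}^f$ is a rational vector with sum $1$, and
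\begin{displaymath}
\sum_{l(i)=s}w^f_i=\sum_{k(i)=s}w^g_i\qquad\textrm{for } 1\leq s\leq r.
\end{displaymath}
It follows that \eqref{eq:identity} holds when each symbol is interpreted by the function that Section 2 associates with its vector. These functions belong to $\Pol\Gamma_0$ by Proposition 1, which proves (ii).

The last assertion follows from (i), (ii) and Theorem 1.
\end{proof}

\section{Constraints on a Two-element Set}

The results of \cite{BGS} concern the two-element set, where a semidefinite solution is rounded by the signs of a linear functional. We now replace the real sign by a $3$-adic one.

Let $A=B=\{-1,1\}$, which we also regard as the set of non-zero elements of the field $\mathbb{F}_3$. A non-zero rational number can be written uniquely as $3^kb$, where $b$ is a quotient of integers prime to $3$. Its \emph{$3$-adic sign} is the residue of $b$ in $\mathbb{F}_3$.

A \emph{witness} of a function $f:\{-1,1\}^n\rightarrow\{-1,1\}$ is a non-zero linear form $\ell$ over $\mathbb{F}_3$ such that $f(y)=\ell(y)$ whenever $\ell(y)\neq 0$. We identify $f$ with its $2^n$-tuple of values. Let $R_n$ consist of the $2n$ functions $y\mapsto\pm y_i$, and let $S_n$ consist of the functions that have a witness and satisfy $f(-y)=-f(y)$. Then $R_n\subseteq S_n$, so $\{(R_n,S_n)\}$ is a template.

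We say that $f$ is \emph{level} if its mean has absolute value less than $1/4$ on every subcube obtained by fixing $12$ coordinates. By averaging, the same is then true when fewer coordinates are fixed. A witness of a level function has at least $13$ non-zero coefficients, since otherwise $f$ would be constant on such a subcube.

\begin{lemma}
Let $f,f'\in S_n$ be level. Let $D$ be a set of six coordinates, let $r\in\{-1,1\}^D$, and write $y=(b,z)$ with $b\in\{-1,1\}^D$. Suppose that, for all $z$,
\begin{itemize}
\item[a)] $f(b,z)=f'(b,z)$ whenever the integer $r\cdot b$ is zero;
\item[b)] $f(-r,z)=f'(r,z)$.
\end{itemize}
Then every witness $\alpha\cdot b+\beta\cdot z$ of $f$ satisfies $\alpha\cdot r=0$ in $\mathbb{F}_3$.
\end{lemma}

\begin{proof}
Let $\alpha'\cdot b+\beta'\cdot z$ be a witness of $f'$. Each of $\beta$ and $\beta'$ has at least seven non-zero entries. Let $(b,b')$ be either $(b,b)$ with $r\cdot b=0$, or $(-r,r)$. Put
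\begin{displaymath}
h(z)=f(b,z)=f'(b',z),\qquad L(z)=\alpha\cdot b+\beta\cdot z,\qquad L'(z)=\alpha'\cdot b'+\beta'\cdot z,
\end{displaymath}
and $M=L+L'$. The function $h$ agrees with each of $L$ and $L'$ wherever that function is non-zero. Hence $M(z)=0$ implies $L(z)=0$, for $z$ with entries $\pm 1$. We show that $L=L'$.

Suppose that $M$ involves at most three coordinates of $z$, and fix these coordinates. On the resulting subcube $M$ is a constant $c$, while $L$ still involves $k\geq 4$ coordinates. The probability of each value of $L$ differs from $1/3$ by at most $\frac{2}{3}2^{-k}$, so it is positive and at most $3/8$. In particular $c\neq 0$. Now $h=c$ where $L=c$, and also where $L=0$, because there $L'=c$. So the mean of $ch$ on the subcube is at least $1/4$. As at most nine coordinates of $y$ have been fixed, this contradicts the assumption that $f$ is level.

Thus $M$ involves at least four coordinates. After changing the signs of some coordinates, we may assume that all of them have coefficient $1$. A sum of two signs takes every value in $\mathbb{F}_3$. So for any two coordinates $i,j$ involved in $M$, there is a zero of $M$ with $z_i=1$ and $z_j=-1$. Interchanging these two entries gives another zero, and hence $\beta_i=\beta_j$. Changing the sign of a coordinate $i$ not involved in $M$ shows likewise that $\beta_i=0$. It follows that $L=\kappa M$ for some $\kappa\in\mathbb{F}_3$. Since neither $L$ nor $L'$ is zero, $\kappa=-1$, and so $L'=-2L=L$.

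We have shown that $(\alpha-\alpha')\cdot b=0$ whenever $r\cdot b=0$, and that $-\alpha\cdot r=\alpha'\cdot r$. By the first statement, the six numbers $(\alpha_i-\alpha'_i)r_i$ are equal, as one sees by comparing two such vectors $b$ that differ in two entries. Their sum is therefore zero, that is, $\alpha\cdot r=\alpha'\cdot r$. With the second statement this gives $\alpha\cdot r=0$.
\end{proof}

\emph{Fact 4} (Gaussian hypercontractivity; see \cite[Chapter 11]{OD}). Let $\xi$ be a standard Gaussian vector in $\mathbb{R}^d$, and put $U_\rho\psi(x)=\E\psi(\rho x+\sqrt{1-\rho^2}\,\xi)$. If $1<p\leq q$ and $\rho^2\leq(p-1)/(q-1)$, then $\|U_\rho\psi\|_q\leq\|\psi\|_p$, the norms being taken with respect to the Gaussian measure.

\begin{proposition}
There are $n$ and $\delta_1>0$ with the following property. Let $d\geq 1$, let $F:\mathbb{R}^d\rightarrow\{-1,1\}$ be a Borel function, and let $g_1,\ldots,g_n$ be independent standard Gaussian vectors in $\mathbb{R}^d$. Then the function
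\begin{displaymath}
f(y)=F\Big(n^{-1/2}\sum_i y_ig_i\Big)
\end{displaymath}
lies outside $S_n$ with probability at least $\delta_1$.
\end{proposition}

\begin{proof}
Let $n=m+12$, where $m$ is a large power of $2$. Put $N=1+64\binom{n}{6}$ and $\delta_1=1/(2N)$, and suppose that $\Pr[f\notin S_n]<\delta_1$. Since the members of $S_n$ are odd, the Gaussian mean of $F$ satisfies $|\E F|\leq\delta_1\leq 1/8$.

We first estimate the probability that $f$ is not level. Fix $12$ coordinates, and let $\bar f$ be the mean of $f$ on the resulting subcube. Let $h^1,\ldots,h^m$ be the rows of a Hadamard matrix of order $m$, indexed by the free coordinates. For a sign vector $s$ on these coordinates, let $\bar f_s$ be the mean of $f$ over the $m$ points of the subcube whose free parts are the entrywise products $sh^j$. Then $\bar f$ is the average of the $\bar f_s$ over all $s$.

The fixed coordinates contribute the same Gaussian vector, of variance $\rho^2=12/n$, to the $m$ arguments of $F$ that occur in $\bar f_s$. The free coordinates contribute independent Gaussian vectors of variance $1-\rho^2$, because the vectors $sh^j$ are orthogonal. For $\nu>0$, we use convexity, then Fact 4 with $p=13$ and $q=m$, and then Hoeffding's lemma, to get
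\begin{displaymath}
\E e^{\nu m\bar f}\leq\|U_\rho e^{\nu F}\|_m^m\leq\big(\E e^{13\nu F}\big)^{m/13}\leq e^{m(\nu/8+13\nu^2/2)}.
\end{displaymath}
Taking $\nu=1/104$ gives $\Pr[\bar f\geq 1/4]\leq e^{-m/1664}$, and the same bound holds for $-\bar f$. Hence, for $m$ large enough,
\begin{displaymath}
\Pr[f\textrm{ is not level}]\leq 2^{13}\binom{n}{12}e^{-m/1664}<\delta_1.
\end{displaymath}

For each set $D$ of six coordinates and each $r\in\{-1,1\}^D$, put
\begin{displaymath}
g'_i=g_i-\frac{r_i}{3}\sum_{j\in D}r_jg_j\quad(i\in D),\qquad g'_i=g_i\quad(i\notin D).
\end{displaymath}
This is the reflection in the hyperplane orthogonal to $r$, so the $g'_i$ are again independent standard Gaussian vectors. The function $f'$ that they define has the same law as $f$, and $f,f'$ satisfy conditions a) and b) of Lemma 3.

Together with $f$, we have $N$ random functions, each of which is level and in $S_n$ with probability greater than $1-2\delta_1=1-1/N$. So in some outcome all of them are. By Lemma 3, a witness of $f$ then satisfies $\alpha\cdot r=0$ for every $D$ and every $r$. Changing one entry of $r$ at a time, we find that all its coefficients vanish, which is impossible.
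\end{proof}

\emph{Fact 5} (Raghavendra \cite{Rag}). Suppose that some instance of a template has a semidefinite solution of value at least $c$, and has $\val_B\leq s$. Under the Unique Games Conjecture \cite{K2}, for every $\varepsilon>0$ it is NP-hard to distinguish the instances with $\val_A\geq c-\varepsilon$ from those with $\val_B\leq s+\varepsilon$.

The theorem is formulated in \cite{Rag} for a single set of relations. Its proof applies equally to pairs of relations, and it is used in that setting in \cite{BGS} and \cite{BC}.

\begin{theorem}
There are a template $\Gamma_1$, consisting of one constraint on a two-element set, and a number $\delta>0$, such that
\begin{itemize}
\item[(i)] $\Gamma_1$ is solved by semidefinite programming;
\item[(ii)] for every $\varepsilon>0$, some instance with $\val_B\leq 1-\delta$ has a semidefinite solution of value at least $1-\varepsilon$.
\end{itemize}
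Under the Unique Games Conjecture, $\Gamma_1$ has no robust algorithm unless $\mathrm{P}=\mathrm{NP}$.
\end{theorem}

\begin{proof}
Take $n$ and $\delta_1$ from Proposition 3, and let $\Gamma_1=\{(R_n,S_n)\}$ and $\delta=\delta_1/2$. On $\{-1,1\}$, the vectors of a semidefinite solution may be replaced by the unit vectors $v_x=v_{x,1}-v_{x,-1}$. The conditions then say that $\langle v_0,v_x\rangle=\E x$ and $\langle v_x,v_{x'}\rangle=\E xx'$ within each clause. Conversely, unit vectors with these properties give a semidefinite solution through $v_{x,\pm 1}=(v_0\pm v_x)/2$.

To prove (i), consider a solution of value $1$. There are finitely many vectors $v_x$, all non-zero, so there is a $\mathbb{Q}$-linear map $\Lambda$ from their rational span to $\mathbb{Q}$ that vanishes at none of them. Assign to $x$ the $3$-adic sign of $\Lambda(v_x)$.

Let $(x_y\mid y\in\{-1,1\}^n)$ be the scope of a clause. If a rational vector $(c_y)$ is orthogonal to all members of $R_n$, then
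\begin{displaymath}
\Big\|\sum_y c_yv_{x_y}\Big\|^2=\E\Big(\sum_y c_yx_y\Big)^2=0,
\end{displaymath}
and so $\sum_y c_y\Lambda(v_{x_y})=0$. Hence $(\Lambda(v_{x_y}))$ lies in the rational span of $R_n$. In other words, $\Lambda(v_{x_y})={\bf w}\cdot y$ for some non-zero ${\bf w}\in\mathbb{Q}^n$. Multiply ${\bf w}$ by a power of $3$, so that its entries are $3$-adic integers not all divisible by $3$. This does not change the signs, and the reduction of ${\bf w}$ modulo $3$ is a witness of the function assigned to the scope. That function is odd, so it belongs to $S_n$.

To prove (ii), we discretize the sphere in the manner of Feige and Schechtman \cite{FS}. Assume $\varepsilon<1$. Partition the unit sphere of $\mathbb{R}^d$ into finitely many Borel sets of diameter at most $1/d$. These sets are the variables, and we choose a point $u_x$ in each set $x$. A random clause is drawn by taking $g_1,\ldots,g_n$ as in Proposition 3, and letting $x_y$ be the set that contains the direction of $\sum_i y_ig_i$. By Proposition 3, every assignment fails this clause with probability at least $\delta_1$.

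For distinct $y,y'$ put
\begin{displaymath}
\epsilon_{yy'}=\langle u_{x_y},u_{x_{y'}}\rangle-\frac{y\cdot y'}{n}.
\end{displaymath}
By the law of large numbers, these numbers tend to $0$ in probability as $d\rightarrow\infty$. Discard the clauses in which some $|\epsilon_{yy'}|$ exceeds $\varepsilon 4^{-n}$. For large $d$ their total probability is less than $\delta_1/4$. Approximating the remaining probabilities by rational numbers, we obtain an instance with $\val_B\leq 1-\delta$. The variables in each of its scopes are distinct, because $y\cdot y'/n\leq 1-2/n$ for $y\neq y'$.

Let $v_0$ and the vectors $e_x$ be orthonormal and orthogonal to $\mathbb{R}^d$, and put $v_x=\sqrt{1-\varepsilon}\,u_x+\sqrt{\varepsilon}\,e_x$. For a clause, take the uniform distribution on $R_n$ with weight $1-\varepsilon$. With weight $\varepsilon$, take the distribution on all sign vectors $(s_y)$ whose density with respect to the uniform one is
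\begin{displaymath}
1+\frac{1-\varepsilon}{\varepsilon}\sum_{\{y,y'\}}\epsilon_{yy'}s_ys_{y'}.
\end{displaymath}
This density is positive, as there are fewer than $4^n$ pairs. In the mixture all first moments vanish, and for $y\neq y'$
\begin{displaymath}
\E x_yx_{y'}=(1-\varepsilon)\Big(\frac{y\cdot y'}{n}+\epsilon_{yy'}\Big)=\langle v_{x_y},v_{x_{y'}}\rangle.
\end{displaymath}
So we have a semidefinite solution of value at least $1-\varepsilon$, and (ii) is proved.

The last assertion follows from (ii) and Fact 5.
\end{proof}

Parts (i) and (ii) of Theorem 3 are unconditional, and they exclude any robust rounding of the semidefinite relaxation of $\Gamma_1$. Unlike the proof of Theorem 1, however, the passage to NP-hardness relies on the Unique Games Conjecture. We do not know whether there is a template on two elements which is solved by linear programming and has no robust algorithm.

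\end{document}
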